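\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\def\cO{\mathcal O}\def\cB{\mathcal B}\def\cA{\mathcal A}\def\cE{\mathcal E}
\def\sG{\mathscr G}\def\sS{\mathscr S}\def\sU{\mathscr U}\def\sZ{\mathscr Z}
\def\sD{\mathscr D}\def\sM{\mathscr M}\def\fm{\mathfrak m}
\def\osG{\overline{\mathscr G}}\def\osS{\overline{\mathscr S}}
\def\bR{\mathbb R}\def\bQ{\mathbb Q}\def\GL{{\rm GL}}\def\X{{\rm X}}
\def\ve{\varepsilon}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\sect}[1]{\par\bigskip\noindent{\bf #1}\par\nobreak\smallskip}
\newcommand{\pf}{\par\smallskip\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\par}
\newcommand{\rf}[1]{\par\smallskip\noindent[#1] }

\begin{document}
\title[Bruhat-Tits theory and wild finite group actions]{Bruhat-Tits theory for all reductive groups and wild finite group actions on buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

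\begin{abstract}
Let $K$ be a strictly Henselian field with a discrete valuation $\omega$ and a possibly imperfect residue field of characteristic $p$. We prove that Bruhat-Tits theory, including the smooth group schemes and the description of their special fibers, is available for every connected reductive $K$-group. Now let $\Theta$ be a finite group of automorphisms of such a group $H$, of order nonzero in $K$, and let $G=(H^\Theta)^\circ$. We show that the set of $\Theta$-fixed points in the building of $H(K)$ agrees with the building of $G(K)$ up to an additive error $c\,\omega(p)/(p-1)$, where $c$ depends only on $\dim H$. This bound is sharp up to the value of $c$. The error is zero if $p$ does not divide the order of $\Theta$; Prasad proved this under the assumption that the theory is available for $H$.
\end{abstract}
\maketitle

\noindent{\bf Introduction.} Throughout, $K$ is a field with a discrete valuation $\omega$ whose valuation ring $\cO$ is Henselian and whose residue field $\kappa$ is separably closed, of characteristic $p\geqslant0$. We fix a uniformizer $\pi$ and normalize $\omega$ by $\omega(\pi)=1$. Following Prasad [P2], we say that {\it Bruhat-Tits theory is available} for a connected reductive $K$-group $G$ if $G(K)$ has an affine building, together with smooth affine $\cO$-group schemes satisfying the conditions listed in 1.2. The enlarged building is then denoted by $\cB(G/K)$.

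Let $\Theta$ be a finite group of $K$-automorphisms of a connected reductive $K$-group $H$, and put $G=(H^\Theta)^\circ$. If the order $\#\Theta$ is nonzero in $K$, then $G$ is reductive [PY1, Thm.\,2.1]. The main theorem of [P3], which for perfect $\kappa$ goes back to Prasad and Yu [PY1], is the following.

\smallskip
\noindent(P) {\it Suppose that Bruhat-Tits theory is available for $H$ and that $p\nmid\#\Theta$. Then it is available for $G$, and $\cB(G/K)=\cB(H/K)^\Theta$.}
\smallskip

We will remove the first hypothesis and determine what happens without the second.

\smallskip
(1) {\it Bruhat-Tits theory is available for every connected reductive $K$-group} (Theorem 3.6).

(2) {\it Suppose that $\#\Theta$ is nonzero in $K$. Put $\ve=0$ if $p\nmid\#\Theta$, and $\ve=\omega(p)/(p-1)$ otherwise. There is a $G(K)$-equivariant injection $\cB(G/K)\to\cB(H/K)^\Theta$ which changes distances by at most $c\ve$, and whose image comes within $c\ve$ of every point of $\cB(H/K)^\Theta$. The constant $c$ depends only on $\dim H$} (Theorem 4.6).
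\smallskip

For $\ve=0$, assertion (2) is the equality in (P), now with no condition on $H$. In 4.7 we show that the bound in (2) has the right order of magnitude, and that there is no bound at all if $\#\Theta$ is allowed to vanish in $K$.

The existence of the building alone is known. For complete fields, with discrete or nondiscrete valuation, it was conjectured by Tits, and its proof was completed by M\"uhlherr, Struyve and Van Maldeghem [MSV], [St], using the classification of Tits indices. Those papers do not construct group schemes. Bruhat and Tits constructed the group schemes for quasi-split groups [BrT2], which covers all groups if $\kappa$ is perfect, and described them for classical groups [BrT3]. Louren\c co [Lo] treats quasi-reductive groups, again for perfect $\kappa$. For general $\kappa$, availability is the standing hypothesis of both [P2] and [P3], and to our knowledge it has not been proved before. Our proof uses (P), but neither the classification nor [MSV], [St].

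That wildly ramified Galois groups can have too many fixed points was noticed by Bruhat and Tits and studied by Rousseau [Rou]. For certain Tits indices, [MSV] exhibits the fixed-point set as a thickened building. For perfect $\kappa$, Landvogt [La] embeds the building of a reductive subgroup isometrically in that of the ambient group. The new feature of (2) is a bound on the whole fixed-point set that is uniform in $K$ and $\Theta$. We do not claim that our map is isometric when $\ve>0$.

The key step for (1) is Proposition 2.2. We rescale finitely many root elements until they are on the verge of generating an unbounded group, realize this critical scale over a Gauss extension of $K$, and examine the special fiber of a smooth model there. The detection of boundedness by eigenvalues comes from [P1], and the critical scale is a weighted form of the ultrametric joint spectral radius, for which see [Br]. The use of smoothening and dilatations to construct Bruhat-Tits group schemes is due to Yu [Y]. For (2), we average over $\Theta$ a grading of the Lie algebra that is almost invariant.

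\sect{1. Smooth models containing a maximal split torus}

\hd{1.1.} In \S\S1--3, $G$ is any connected reductive $K$-group. Let $S$ be a maximal $K$-split torus of $G$, with centralizer $Z$ and normalizer $N$, and let $C$ be the maximal split central torus of $G$. Let $\Phi$ be the root system and $\Phi'$ the set of nondivisible roots. For $a\in\Phi'$, let $U_a$ be the root group; it contains $U_{2a}$ if $2a\in\Phi$. For $u\in U_a$ we write $t\cdot u=a^\vee(t)ua^\vee(t)^{-1}$.

Put $V(S)=\bR\otimes\X_*(S)$. Independently of any building, there is an affine space $A$ under $V(S)/V(C)$ with an affine action $\nu$ of $N(K)$, characterized as follows [T, 1.2]: its linear part is the Weyl group action, and $z\in Z(K)$ acts by the vector $v$ with $\chi(v)=-\omega(\chi(z))$ for all $K$-characters $\chi$ of $Z$. A bounded subgroup of $N(K)$ has finite image under $\nu$, so it fixes a point of $A$.

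For $u\in U_a(K)-\{1\}$, the set $U_{-a}(K)uU_{-a}(K)$ meets $N(K)$ in a single element $m(u)=u'uu''$. We have $m(u')=m(u'')=m(u)$, and $\nu(m(u))$ is the reflection in a hyperplane parallel to $\ker a$ [T, 1.4]. Let $\psi_u$ be the affine function on $A$ with gradient $a$ that vanishes on this hyperplane, and put $\psi_1=\infty$. For $n\in N(K)$ and $t\in K^\times$,
\[
\psi_{u'}=\psi_{u''}=-\psi_u,\qquad \psi_{nun^{-1}}=\psi_u\circ\nu(n)^{-1},\qquad \psi_{t\cdot u}=\psi_u+2\omega(t).\tag{$*$}
\]
For $\Omega\subset A$, let $U_{a,\Omega}$ be the set of $u\in U_a(K)$ with $\psi_u\geqslant0$ on $\Omega$. It is not yet known to be a group.

Let $E$ be a Henselian discretely valued extension of $K$ over which $S$ remains a maximal split torus. Then the same $A$ serves for $G_E$, and $\nu$ and $\psi$ extend to $E$-points.

\hd{1.2.} We recall from [P2, 1.8, 1.9] what availability of Bruhat-Tits theory means. First, $G(K)$ must act by polysimplicial isometries on an affine building, whose apartments correspond equivariantly and bijectively to the maximal $K$-split tori. The apartment of $S$ must be $(A,\nu)$, and the $K$-points of the derived group must act transitively on pairs formed by an apartment and one of its chambers. The enlarged building $\cB(G/K)$ is the product of this building with $V(C)$.

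Let $G(K)^\natural$ be the subgroup of $G(K)$ on which all $K$-characters of $G$ take unit values. For nonempty bounded $\Omega\subset A$, let $G(K)^\Omega$ be the pointwise stabilizer of $\Omega$ in $G(K)^\natural$. The remaining conditions are these.

\smallskip
(G1) There is a smooth affine $\cO$-group scheme $\sG_\Omega$ with generic fiber $G$ and $\sG_\Omega(\cO)=G(K)^\Omega$. The torus $S$ extends to a closed $\cO$-torus of the neutral component $\sG^\circ_\Omega$, and the special fiber of this torus is a maximal torus of the special fiber $\osG^\circ_\Omega$.

(G2) If $\Omega$ lies in a facet $F$, then $\sG^\circ_\Omega=\sG^\circ_F$. The set of points fixed by $\sG^\circ_F(\cO)$ is the closure $\overline F$.

(G3) Let $F'$ be a face of a facet $F\subset A$. Let $\lambda\in\X_*(S)$ be such that each root has the same sign on $\lambda$ as on a vector from a point of $F'$ to a point of $F$. Then $\osG^\circ_F\to\osG^\circ_{F'}$ has smooth unipotent kernel. Its image $Q_F$ is the pseudo-parabolic subgroup $P_{\osG^\circ_{F'}}(\lambda)R$, where $R$ is the $\kappa$-unipotent radical of $\osG^\circ_{F'}$. The inverse image of $Q_F(\kappa)$ in $\sG^\circ_{F'}(\cO)$ is $\sG^\circ_F(\cO)$. The map $F\mapsto Q_F$ is an order-reversing bijection from the facets of the building having $F'$ as a face onto the pseudo-parabolic $\kappa$-subgroups of $\osG^\circ_{F'}$.

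\hd{1.3.} Let $E$ be as in 1.1, with valuation ring $\cO_E$ and residue field $k$. Let $\sS$ be the split $\cO_E$-torus with generic fiber $S$. An {\it $S$-model} is a smooth affine $\cO_E$-group scheme $\sG$ with generic fiber $G_E$ that contains $\sS$ as a closed subgroup. We write $\osG^\circ$ for the identity component of its special fiber, and $\bar g$ for the reduction of $g\in\sG(\cO_E)$.

Fix a faithful representation $G\hookrightarrow\GL(W)$. A lattice $\Lambda\subset W_E$ is {\it graded} if it is the sum of its intersections with the weight spaces of $S$. Let $\sG_\Lambda$ be the group smoothening [BLR, 7.1, Thm.\,5] of the schematic closure of $G_E$ in $\GL(\Lambda)$. It is smooth and affine, it acts on $\Lambda$, and $\sG_\Lambda(\cO_E)$ is the stabilizer of $\Lambda$ in $G(E)$. If $\Lambda$ is graded, the universal property of the smoothening shows that $\sG_\Lambda$ is an $S$-model.

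Every $S$-model $\sG$ has the following properties.

\smallskip
(a) The special fiber $\osS$ of $\sS$ is a maximal $k$-split torus of $\osG^\circ$. Indeed, a larger one would lift to a split torus of $\sG$, since $\cO_E$ is Henselian [SGA3, XI, 4.2; IX, 2.5, 6.6].

(b) For $\lambda\in\X_*(S)$, the subgroups $U_\sG(\lambda)$, $Z_\sG(\lambda)$ and $P_\sG(\lambda)$ are closed and smooth, and the first has connected fibers. The product map $U_\sG(\lambda)\times Z_\sG(\lambda)\times U_\sG(-\lambda)\to\sG$ is an open immersion [CGP, Prop.\,2.1.8]. Its image is called the open cell.

(c) For $a\in\Phi'$, let $\sG_a$ be the centralizer of the codimension one subtorus of $\sS$ killed by $a$. It is smooth, and $\sU_a:=U_{\sG_a}(a^\vee)$ satisfies $\sU_a(\cO_E)=U_a(E)\cap\sG(\cO_E)$. For $u\in\sU_a(\cO_E)$, the map $t\mapsto t\cdot u$ extends to an $\cO_E$-morphism $\mathbb A^1\to\sU_a$ sending $0$ to $1$. If no root vanishes on $\lambda$, then the product map $\prod\sU_a\to U_\sG(\lambda)$, taken in any order over the $a\in\Phi'$ with $\langle a,\lambda\rangle>0$, is an isomorphism. This can be checked on fibers, where it is [CGP, Thm.\,3.3.11].

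\hd{Lemma 1.4.} {\it Let $\sG$ be an $S$-model and $u\in\sU_a(\cO_E)$. If $\bar u$ does not lie in the $k$-unipotent radical of $\osG^\circ$, then $m(u)\in\sG(\cO_E)$.}

\pf Let $J$ be the identity component of the special fiber of $\sG_a$, and $R$ its $k$-unipotent radical. Torus centralizers in pseudo-reductive groups are pseudo-reductive, so $R$ lies in the $k$-unipotent radical of $\osG^\circ$. Thus $\bar u\notin R$.

Put $\lambda=a^\vee$. We have $Z_J(\lambda)=Z_J(\osS)$, so by 1.3(a), $P:=P_J(-\lambda)R$ is a minimal pseudo-parabolic $k$-subgroup of $J$ [CGP, Prop.\,C.2.4]. The image of $\bar u$ in $J/R$ is a nontrivial element of $U_{J/R}(\lambda)$, so $\bar u\notin P$. By the Bruhat decomposition $J(k)=P(k)N_J(\osS)(k)P(k)$ [CGP, Thm.\,C.2.8], we have $\bar u\in P(k)\bar nP(k)$ for some $\bar n\in J(k)$ that normalizes $\osS$ without centralizing it. As $\bar n$ acts on $\osS$ with finite order and fixes the subtorus killed by $a$, it sends $a$ to $-a$. Hence $\bar n^{-1}P\bar n=P_J(\lambda)R$, and
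\[
\bar n^{-1}\bar u\in P_J(\lambda)\,R\,P_J(-\lambda)=U_J(\lambda)P_J(-\lambda).
\]
The equality holds because the connected solvable group $R$ equals $U_R(\lambda)P_R(-\lambda)$ [CGP, Prop.\,2.1.12(1)].

The normalizer of $\sS$ in $\sG_a$ is smooth [SGA3, XI, 5.3], so $\bar n$ lifts to an element $n\in N(E)\cap\sG_a(\cO_E)$. The reduction of $n^{-1}u$ lies in the open cell of $\sG_a$, hence so does $n^{-1}u$. Write $n^{-1}u=u_+zu_-$ with $u_\pm\in U_{\pm a}(E)$ and $z\in Z(E)\cap\sG(\cO_E)$. Then $u=(nu_+n^{-1})(nz)u_-$ with $nu_+n^{-1}\in U_{-a}(E)$. Therefore $m(u)=nz$.\epf

\hd{Lemma 1.5.} {\it Let $\sG$ be an $S$-model over $\cO$ with connected fibers. Then $\sG(\cO)$ is generated by its intersections with $Z(K)$ and with the groups $U_a(K)$.}

\pf Let $\mathscr C$ be the open cell for a cocharacter on which no root vanishes, and let $g\in\sG(\cO)$. The smooth scheme $g\mathscr C\cap\mathscr C$ has nonempty special fiber, so it has an $\cO$-point. Thus $g\in\mathscr C(\cO)\mathscr C(\cO)^{-1}$. Now use 1.3(c).\epf

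\sect{2. Valuation of the root datum}

In this section we assume that {\it $S$ remains a maximal split torus over every finite tamely ramified extension $L$ of $K$}. Each such $G_L$ inherits this assumption, so the results below may also be applied over $L$. The union of the groups $\omega(L^\times)$ is dense in $\bR$.

For $r\in\bQ$, let $K_r$ be the completion of $K(t)$ for the Gauss valuation $\omega(\sum c_jt^j)=\min_j(\omega(c_j)+jr)$. This valuation is discrete.

\hd{Lemma 2.1.} {\it $S$ remains a maximal split torus over $K_r$.}

\pf For each $s$, the closed immersions $\GL_1^s\to G$ that are homomorphisms are parametrized by a smooth $K$-scheme [SGA3, XI, 4.2; IX, 6.8]. So it suffices to show that a smooth $K$-scheme $X$ with a $K_r$-point $\xi$ has a point over a finite tamely ramified extension of $K$.

After shrinking $X$, we may suppose that it is defined in an affine space by equations $f_1=\dots=f_e=0$, and that an $e\times e$ minor $\delta$ of the Jacobian matrix is invertible on $X$. After rescaling the coordinates and the equations, the $f_i$ have coefficients in $\cO$ and the coordinates of $\xi$ have positive valuation. A point $\eta$ of the affine space, with coordinates in $K(t)$ and close enough to $\xi$, satisfies
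\[
\omega(\eta_j)>0,\qquad \omega(f_i(\eta))>2\omega(\delta(\eta))\qquad\text{for all } i,j.
\]
For a nonzero polynomial $f=\sum c_jt^j$ and $\rho$ slightly larger than $r$, the minimum of the numbers $\omega(c_j)+j\rho$ is attained only once. It then equals $\omega(f(\tau))$ whenever $\omega(\tau)=\rho$, and it tends to $\omega(f)$ as $\rho\to r$. So the displayed inequalities survive the substitution $t=\pi^{h/m}$, where $p\nmid m$ and $h/m$ is slightly larger than $r$. Newton's lemma over the Henselian field $K(\pi^{1/m})$ now gives a point of $X$.\epf

\smallskip
We will use the following case of Shirshov's theorem [Ro, \S4.2]. {\it Let $B$ be the $\cO_E$-algebra generated by finitely many elements of ${\rm End}(W_E)$. If all products of at most $2\dim W$ generators are integral over $\cO_E$, then $B$ is a finitely generated $\cO_E$-module.}

\hd{Proposition 2.2.} {\it Let $x\in A$, and let $u_i\in U_{a_i,x}$ be finitely many elements, where $a_i\in\Phi'$. Then there is a graded lattice in $W$ that is stable under all the $u_i$.}

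\pf Write $t\cdot u_i=1+\sum_{j\geqslant1}t^ju_{ij}$. Each $u_{ij}\in{\rm End}(W)$ is homogeneous for $S$, of weight $ja_i/2$. Give the letter $u_{ij}$ the degree $j$. For a nonempty word $w$ in these letters, let $e(w)\in\bQ\cup\{\infty\}$ be the least valuation of an eigenvalue of $w$. Put
\[
r=\max_w\,\bigl(-e(w)/\deg w\bigr)\in\bQ\cup\{-\infty\},
\]
where $w$ runs over the nonempty words of length at most $2\dim W$.

Suppose that $E$ is a discretely valued extension of $K$ and that $t\in E^\times$ satisfies $\omega(t)\geqslant r$. By Shirshov's theorem, the elements $t^ju_{ij}$ generate an $\cO_E$-algebra that is a finitely generated module. Applying this algebra to a graded lattice, we get a graded lattice $\Lambda\subset W_E$ that is stable under all the $t^ju_{ij}$, and hence under the unipotent elements $t\cdot u_i$ and their inverses. If $r\leqslant0$, we take $E=K$ and $t=1$, and we are done.

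Assume that $r>0$. Take $E=K_r$, with $t$ the variable. By Lemma 2.1, the results of \S1 apply to the $S$-model $\sG=\sG_\Lambda$. Put $v_i=t\cdot u_i\in\sU_{a_i}(\cO_E)$. Let $R$ be the $k$-unipotent radical of $\osG^\circ$, and $I$ the set of $i$ such that $\bar v_i\notin R$.

We claim that no $\mu\in\X_*(S)$ satisfies $\langle a_i,\mu\rangle>0$ for all $i\in I$. If there were such a $\mu$, all the $\bar v_i$ would lie in the unipotent group $U_{\osG^\circ}(\mu)R$, which is normalized by $\osS$. In a suitable basis of $\Lambda\otimes k$, the elements $s\cdot\bar v_i$, $s\in k^\times$, would then all be upper unitriangular. As $k$ is infinite, the reductions of all the $t^ju_{ij}$ would be strictly upper triangular. But for a word $w$ attaining the maximum $r$, the product $t^{\deg w}w$ has an eigenvalue that is a unit, so its reduction is not nilpotent. This proves the claim.

It follows that $\sum_{i\in I}c_ia_i=0$ for some real numbers $c_i\geqslant0$, not all zero. The affine function $f=\sum_{i\in I}c_i\psi_{v_i}$ is then constant. By Lemma 1.4, the elements $m(v_i)$, $i\in I$, lie in the bounded group $N(E)\cap\sG(\cO_E)$. So they have a common fixed point in $A$, and $f$ vanishes there. On the other hand, $(*)$ gives $f(x)=\sum c_i(\psi_{u_i}(x)+2r)>0$. This is a contradiction.\epf

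\smallskip
For $x\in A$, let $\Gamma_x$ be the group generated by $\sS(\cO)$ and the sets $U_{a,x}$, $a\in\Phi'$.

\hd{Lemma 2.3.} {\it Let $g=\prod w_a$, where $w_a\in U_a(K)$ and $a$ runs, in some order, over the nondivisible roots of a positive system. If $g\in\Gamma_x$, then $w_a\in U_{a,x}$ for all $a$.}

\pf Suppose that $w=w_a$ satisfies $\psi_w(x)<0$. Choose a finite tamely ramified extension $L$ and $t\in L^\times$ with $0<2\omega(t)<-\psi_w(x)$. Put $s=a^\vee(t)$ and write $m(w)=w'ww''$. By $(*)$, the functions $\psi$ attached to $w'$, $w''$, $sw's^{-1}$ and $sw''s^{-1}$ are positive at $x$. We apply Proposition 2.2 over $L$ to these four elements and to the root elements in an expression of $g$ as an element of $\Gamma_x$. This gives an $S$-model $\sG$ over $\cO_L$ such that $\sG(\cO_L)$ contains $g$ and the four elements. By 1.3(c), $\sG(\cO_L)$ also contains $w$ and $sws^{-1}=t\cdot w$. So it contains $m(w)$ and $sm(w)s^{-1}$. These act on $A$ as reflections in distinct parallel hyperplanes, which is impossible in a bounded group.\epf

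\smallskip
Fix $o\in A$. For $a\in\Phi'$ and $u\in U_a(K)$, put $\varphi_a(u)=\psi_u(o)$. If $2a\in\Phi$, put $\varphi_{2a}=2\varphi_a$ on $U_{2a}(K)$.

\hd{Proposition 2.4.} {\it The family $(\varphi_a)_{a\in\Phi}$ is a discrete valuation of the root datum of $G(K)$, and the groups $U_{a,x}$ are bounded.}

\pf We check the axioms (V0)--(V5) of [BrT1, 6.2.1]. Axiom (V4) holds by definition, and (V0), (V2), (V5) follow from $(*)$. Discreteness holds because the product of two parallel reflections $\nu(m(u))$ lies in the lattice $\nu(Z(K))$. By Lemma 2.3, $U_{a,x}=\Gamma_x\cap U_a(K)$ is a group, which is (V1).

Axiom (V3) concerns roots $a,b$ with $b\notin-\bR_{>0}a$, and elements $u,v$ with $\varphi_a(u)\geqslant h$ and $\varphi_b(v)\geqslant l$. It asks that the commutator $(u,v)$ be a product of elements $w\in U_{ia+jb}(K)$, where $i,j$ are positive integers, with $\varphi_{ia+jb}(w)\geqslant ih+jl$.

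Suppose that $a$ and $b$ are linearly independent. Choose $x$ with $a(x-o)=-h$ and $b(x-o)=-l$. Then $(u,v)\in\Gamma_x$. This commutator is a product of elements $w\in U_{ia+jb}(K)$, one for each ray containing such a root. Lemma 2.3 gives $\psi_w(x)\geqslant0$, which is the required inequality.

In the remaining cases the commutator is trivial unless $a=b$ and $2a\in\Phi$. It is then given by a bilinear map on the vector group $U_a/U_{2a}$, so $(u,v)=(t\cdot u,t^{-1}\cdot v)$. For $t\in L^\times$, with $L/K$ finite and tamely ramified, (V1) over $L$ gives $\varphi_a((u,v))\geqslant\min(h+2\omega(t),\,l-2\omega(t))$. Letting $\omega(t)$ approach $(l-h)/4$, we get $\varphi_{2a}((u,v))\geqslant h+l$.

Finally, the Zariski closure of $\Gamma_x$ contains $S$, and hence by $(*)$ all the $U_a$. So it is the subgroup generated by these, which is connected and normal in $G$, hence reductive. An unbounded Zariski-dense subgroup of the $K$-points of a connected reductive group contains an element with a nonintegral eigenvalue ([P1]; [P2, Lemma 1.4]). By Proposition 2.2, each element of $\Gamma_x$ stabilizes a lattice. So $\Gamma_x$ is bounded.\epf

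\sect{3. Bruhat-Tits theory for an arbitrary reductive group}

\hd{3.1.} We drop the assumption of \S2. In 3.1--3.5 we assume only that {\it the conclusion of Proposition 2.4 holds for $G$}.

The valuation defines a building with the properties listed in the first paragraph of 1.2 [BrT1, \S\S6.5, 7.4]. Its walls in $A$ are the zero sets of the $\psi_u$. For nonempty bounded $\Omega\subset A$, let $U_\Omega$ be the group generated by the $U_{a,\Omega}$, let $U_\Omega^\pm$ be their products over the positive and the negative roots in $\Phi'$, and put $N_\Omega=N(K)\cap G(K)^\Omega$. We need the following facts from [BrT1, \S\S7.1, 7.3, 7.4].

\smallskip
(i) $G(K)^\Omega=U_\Omega^+U_\Omega^-N_\Omega$ and $G(K)^\Omega\cap U_a(K)=U_{a,\Omega}$.

(ii) $U_\Omega$ acts transitively on the apartments containing $\Omega$.

(iii) $G(K)=G(K)^xN(K)G(K)^x$ for $x\in A$.
\smallskip

The group $Z(K)\cap G(K)^\Omega$ is the maximal bounded subgroup $Z(K)_b$ of $Z(K)$ [P2, 1.6], and it has finite index in $N_\Omega$. So $G(K)^\Omega$ is bounded, by (i).

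We also use the extension principle [BrT2, 1.7]: a morphism between the generic fibers of two smooth affine $\cO$-schemes extends over $\cO$ if it carries $\cO$-points to $\cO$-points.

\hd{Proposition 3.2.} {\it Condition {\rm(G1)} holds.}

\pf Let $x$ be a vertex of $A$. The bounded group $G(K)^x$ stabilizes a lattice $\Lambda_x\subset W$. Let $\Gamma$ be the stabilizer of $\Lambda_x$ in $G(K)$. It is bounded, so it lies in $G(K)^\natural$, and $\Gamma\cap N(K)$ fixes a point of $A$. This point is $x$, because $\Gamma$ contains reflections in all the walls through $x$. Now 3.1(iii) gives $\Gamma=G(K)^x$.

Let $\widetilde\Omega$ be the intersection of the half-spaces $\{\psi_u\geqslant0\}$ that contain $\Omega$. It is the convex hull of finitely many vertices $x_i$. So $\Gamma_0:=G(K)^{\widetilde\Omega}$ is the stabilizer of the lattice $\bigoplus\Lambda_{x_i}$. By 1.3, $\Gamma_0=\sG_0(\cO)$ for a smooth affine group scheme $\sG_0$ with generic fiber $G$. As $U_\Omega=U_{\widetilde\Omega}$, and $N_\Omega$ stabilizes $\widetilde\Omega$ and acts on it through a finite group, $\Gamma_0$ is a normal subgroup of finite index in $G(K)^\Omega$.

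Glue the translates $g\sG_0$, for $g\in G(K)^\Omega/\Gamma_0$, along their generic fiber $G$. Conjugation by $g$ extends to $\sG_0$, so the result is a smooth group scheme $\sG_\Omega$ of finite type, with $\sG_\Omega(\cO)=G(K)^\Omega$. For $g\notin\Gamma_0$, the point $1\in G(K)$ is not an $\cO$-point of the affine scheme $g\sG_0$, so it is closed in that scheme. Thus the identity section is closed and $\sG_\Omega$ is separated. A flat separated $\cO$-group scheme of finite type with affine generic fiber is affine [An, Prop.\,2.3.1]. So $\sG_\Omega$ is affine.

Since $\sS(\cO)\subset G(K)^\Omega$, the inclusion of $S$ extends to $\sS\to\sG_\Omega$, and this is a closed immersion [SGA3, IX, 2.5, 6.8]. The last assertion of (G1) follows from 1.3(a), as $\kappa$ is separably closed.\epf

\hd{Proposition 3.3.} {\it Condition {\rm(G2)} holds.}

\pf The centralizer $\sZ$ of $\sS$ in $\sG_\Omega$ is smooth and affine, with generic fiber $Z$ and $\sZ(\cO)=Z(K)_b$. So it does not depend on $\Omega$. The group scheme $\sG^\circ_\Omega$ is affine [PY2, \S3.5], and it contains the $\sU_a$. The centralizer of $\sS$ in it has connected fibers, so it is $\sZ^\circ$. By Lemma 1.5, $\sG^\circ_\Omega(\cO)$ is generated by $\sZ^\circ(\cO)$ and $U_\Omega$. If $\Omega\subset F$, then $U_\Omega=U_F$, and so $\sG^\circ_\Omega=\sG^\circ_F$.

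A point $y$ fixed by $\sG^\circ_F(\cO)$ lies in an apartment containing $F$. By 3.1(ii), an element of $U_F$ moves $y$ into $A$, so $y\in A$. By 3.1(i), $y$ lies in every half-space $\{\psi_u\geqslant0\}$ that contains $F$. Hence $y\in\overline F$.\epf

\hd{Lemma 3.4.} {\it Let $x\in A$ and $u\in U_{a,x}$, and let $R$ be the $\kappa$-unipotent radical of $\osG^\circ_x$. Then $\bar u\in R$ if and only if $\psi_u(x)>0$.}

\pf If $\bar u\notin R$, then $m(u)$ fixes $x$ by Lemma 1.4, so $\psi_u(x)=0$. Conversely, let $\psi_u(x)=0$ and write $m(u)=u'uu''$. By $(*)$, $u'$ and $u''$ lie in $U_{-a,x}$. If $\bar u$ were in $R$, the image of $m(u)$ in $J=\osG^\circ_x/R$ would lie in $U_J(-a^\vee)$. It normalizes $\osS$, so its commutators with $\osS$ would lie in $\osS\cap U_J(-a^\vee)=1$. But $m(u)$ acts nontrivially on $\osS$.\epf

\hd{Proposition 3.5.} {\it Condition {\rm(G3)} holds.}

\pf We keep the notation of (G3), fix $x\in F'$, and put $\sG=\sG^\circ_{F'}$ and $Q=P_{\osG^\circ}(\lambda)R$. Let $u\in U_{a,x}$. If $\langle a,\lambda\rangle\geqslant0$, then $\bar u\in Q$ and $u\in U_{a,F}$. If $\langle a,\lambda\rangle<0$, then by Lemma 3.4,
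\[
\bar u\in Q\iff\bar u\in R\iff\psi_u(x)>0\iff u\in U_{a,F}.
\]

Let $\sD$ be the dilatation of $Q$ in $\sG$ [BLR, 3.2]. It is an $S$-model, and $\sD(\cO)$ is the inverse image of $Q(\kappa)$ in $\sG(\cO)$. Since $Q$ is smooth, it is locally cut out by $\pi$ and part of a system of \'etale coordinates, say $\xi_1,\dots,\xi_e$, and $\sD$ is obtained by adjoining the $\xi_i/\pi$. So the special fiber of $\sD$ is a bundle of affine spaces over $Q$. In particular it is connected, and it maps onto $Q$ with smooth connected kernel. This kernel is normal and meets the maximal torus $\osS$ trivially, so it is unipotent.

We have seen that $\sD(\cO)\cap U_a(K)=U_{a,F}$. Also $\sD(\cO)\cap Z(K)=\sZ^\circ(\cO)$, since $Q$ contains the centralizer of $\osS$. Lemma 1.5 gives $\sD(\cO)=\sG^\circ_F(\cO)$, and hence $\sD=\sG^\circ_F$. This proves all but the last assertion of (G3).

For facets $F_1,F_2$ having $F'$ as a face, it follows that $Q_{F_1}\supset Q_{F_2}$ if and only if $\sG^\circ_{F_1}(\cO)\supset\sG^\circ_{F_2}(\cO)$. By (G2), this holds if and only if $F_1\subset\overline F_2$. It remains to prove surjectivity. Maximal tori of $\osG^\circ$ are conjugate under $\osG^\circ(\kappa)$ [CGP, Thm.\,C.2.3], and $\sG(\cO)$ maps onto this group. So we need only consider the subgroups $P_{\osG^\circ}(\mu)R$ with $\mu\in\X_*(S)$. Such a subgroup is $Q_F$ for the facet $F$ that contains $x+s\mu$ for small $s>0$.\epf

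\hd{Theorem 3.6.} {\it Bruhat-Tits theory is available over $K$ for every connected reductive $K$-group $G$.}

\pf Among the finite tamely ramified extensions of $K$, choose $L$ so that the $L$-rank of $G$ is as large as possible. Then Proposition 2.4 applies to $G_L$. Put $H={\rm R}_{L/K}(G_L)$. The identification $H(K)=G(L)$ matches the root data, the spaces $(A,\nu)$ and the bounded subsets. So the conclusion of Proposition 2.4 holds for $H$. By 3.1--3.5, Bruhat-Tits theory is available for $H$ over $K$. The extension $L/K$ is Galois of degree not divisible by $p$, and $G=H^{{\rm Gal}(L/K)}$. Now apply (P).\epf

\hd{Remark 3.7.} Let $K_0$ be any Henselian discretely valued field. Applied to the maximal unramified extension of $K_0$, the theorem supplies the hypothesis under which [P2] descends Bruhat-Tits theory to $K_0$.

\sect{4. Fixed points of a finite group of order divisible by $p$}

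\hd{4.1.} In view of Theorem 3.6, the following facts hold for every connected reductive $K$-group $G$.

\smallskip
(a) Two apartments containing a nonempty bounded set $\Omega$ are conjugate under $\sG^\circ_\Omega(\cO)$. For $x\in A$, the group $\sG^\circ_x(\cO)\cap N(K)$ contains reflections in all the walls through $x$. (See Proposition 3.4 and the proof of Proposition 3.16 in [P3], with the trivial group of automorphisms.)

(b) A bounded subgroup of $G(K)$ fixes a point in every nonempty closed convex set that it stabilizes [P2, 1.12]. For a split torus $S_1\subset G$, the points of $\cB(G/K)$ fixed by the maximal bounded subgroup of $S_1(K)$ form the enlarged building of $Z_G(S_1)$ [P3, Cor.\,2.3]. This is the product of a Euclidean space with the building of the derived group of $Z_G(S_1)$.

(c) If $u\in U_a(K)$ fixes $x\in A$, then it fixes every $y\in A$ with $a(y-x)\geqslant0$. Indeed, for $\lambda\in\X_*(S)$ with $\langle a,\lambda\rangle\geqslant0$, we have $u\in P_{\sG_x}(\lambda)(\cO)$. So $\lambda(\pi)u\lambda(\pi)^{-1}$ fixes $x$, that is, $u$ fixes $x+\lambda$. The assertion follows by convexity. Thus the fixed points in $A$ of an element $u\ne1$ form a half-space, which is a union of facets by 1.3(c) and (G2). Conjugating $u$ by the powers of $a^\vee(\pi)$, we see that $a$ varies by at most $2$ on any facet.

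\hd{4.2.} Now let $H$, $\Theta$, $G$ and $\ve$ be as in assertion (2) of the Introduction, and put $n=\dim H$. We metrize $\cB(H/K)$ as follows. On the apartments of the derived group we use the norm $\|v\|^2=\sum_b b(v)^2$, the sum being over the relative roots of $H$. On the central factor we use any $\Theta$-invariant Euclidean norm. For a maximal $K$-split torus $S$ of $G$, this induces a norm on $V(S)$ that is invariant under the Weyl group of $G$, and hence a metric on $\cB(G/K)$. We denote all these metrics by $d$.

In 4.3--4.5 we assume that $p$ divides $\#\Theta$. Then $K$ has characteristic zero and $\ve=\omega(p)/(p-1)$. We write $\beta\ll\ve$ if $\beta\leqslant c\ve$ for a constant $c$ depending only on $n$. Recall that $\omega(j!)\leqslant j\ve$, and that $\omega(1-\zeta)\leqslant\ve$ for every root of unity $\zeta\ne1$, with equality if $\zeta$ has order $p$. An element of $\Theta$ of order $p$ has an eigenvalue $\zeta$ of order $p$ on ${\rm Lie}(H)$. Hence $[K(\zeta):K]\leqslant n$ and $\ve\geqslant1/n$. Thus $1\ll\ve$.

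\hd{Lemma 4.3.} {\it There is an integer $\ell_0\geqslant0$ with $\ell_0\ll\ve$ and the following property. Let $\Theta$ act linearly on a $K$-vector space $W$ of dimension at most $n^2$. Let $\Lambda\subset W$ be a lattice, and let $\xi\in W$ satisfy $\theta\xi-\xi\in\Lambda$ for all $\theta\in\Theta$. Then the average $\xi'$ of the $\theta\xi$ satisfies $\xi'-\xi\in\pi^{-\ell_0}\Lambda$.}

\pf We replace $\Theta$ by its image in $\GL(W)$ and work over an algebraic closure of $K$. By Jordan's theorem [CR, 36.13], $\Theta$ has an abelian normal subgroup $\Theta_0$ whose index $j$ is bounded in terms of $n$. For each nontrivial character $\chi$ of $\Theta_0$ occurring in $W$, choose $\theta_\chi\in\Theta_0$ with $\chi(\theta_\chi)\neq1$. With $\sigma$ running over representatives of $\Theta/\Theta_0$, consider the element
\[
\sum_\theta f_\theta\,\theta=\frac1j\sum_\sigma\sigma\prod_\chi\frac{\theta_\chi-\chi(\theta_\chi)}{1-\chi(\theta_\chi)}
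\]
of the group algebra. The product over $\chi$ acts on $W$ as the projection onto $W^{\Theta_0}$, so the whole element acts as averaging over $\Theta$. We have $\sum f_\theta=1$ and $\omega(f_\theta)\geqslant-(j+n^2)\ve$. Since $\xi'-\xi=\sum f_\theta(\theta\xi-\xi)$, the lemma follows.\epf

\hd{Proposition 4.4.} {\it There are constants $c_1,c_2$, depending only on $n$, with the following property. Let $S_1$ be a split torus of $G$, and $M$ the derived group of $Z_H(S_1)$. Suppose that $x,y\in\cB(M/K)^\Theta$ and $d(x,y)\geqslant c_1\ve$. Then $M\cap G$ contains a nontrivial split torus $S'$ such that $x$ is within $c_2\ve$ of $\cB(Z_M(S')/K)$.}

\pf Put $\ell=1+n\,\omega((3n)!)$ and $k=\ell+\ell_0$, so that $k\ll\ve$. Let $T$ be a maximal split torus of $M$ whose apartment contains $x$ and $y$. Put $v=y-x$, and choose a basis $\Delta$ of the root system of $(M,T)$ for which $v$ is dominant. For given $n$, there are only finitely many possibilities for the relative root system of $H$ together with its subsystem belonging to $M$. So $\|v\|$ and $\max_{\alpha\in\Delta}\alpha(v)$ are comparable, with constants depending only on $n$. If $c_1$ is large enough, we may therefore move $y$ towards $x$ and assume that $\max_\alpha\alpha(v)=4k$. Then $d(x,y)\ll\ve$.

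Let $z$ be the midpoint of the geodesic $[xy]$. We write $\sM_\Omega$ for the group schemes of $M$, and put $\fm={\rm Lie}(M)$ and $\Lambda={\rm Lie}(\sM_z)$. The lattice $\Lambda\subset\fm$ is graded by the weights of $T$, and it is stable under $\Theta$ and $\sM_z(\cO)$. Congruences between operators will be taken in ${\rm End}(\Lambda)$.

\smallskip
{\it An almost invariant grading.} Define $\lambda\in V(T)$ by $\alpha(\lambda)=1$ if $\alpha(v)=4k$, and $\alpha(\lambda)=0$ for the other $\alpha\in\Delta$. For every root $b$, the number $b(\lambda)$ is an integer of absolute value at most $n$, and $b(\lambda)\ne0$ implies $|b(v)|\geqslant4k$. Two choices of $\Delta$ differ by a product of reflections in simple roots vanishing on $v$, and these reflections fix $\lambda$. So $\lambda$ depends only on $v$, and every automorphism of the root system that fixes $v$ also fixes $\lambda$. Let $\fm=\bigoplus_{|i|\leqslant n}\fm(i)$ be the grading defined by $\lambda$, and let $D_0$ be the derivation that acts on $\fm(i)$ as $i$. It preserves $\Lambda$.

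We claim that ${\rm Ad}(h)$ commutes with $D_0$ modulo $\pi^k$ for all $h\in\sM^\circ_{[xy]}(\cO)$. By Lemma 1.5 we may assume that $h$ lies in the centralizer of $T$ or in a root group $U_b$. In the first case, and in the second if $b(\lambda)=0$, the two operators commute. Otherwise $|b(v)|\geqslant4k$. As $h$ fixes $x$ and $y$, it then fixes $z-kb^\vee$ by 4.1(c). This means that $h=\pi^k\cdot h_1$, where $h_1\in U_b(K)$ fixes $z$. By 1.3(c), $h\equiv1$ modulo $\pi^k$ in $\sM_z$, and the claim follows.

Let $\theta\in\Theta$. By 4.1(a), there is an $h\in\sM^\circ_{[xy]}(\cO)$ such that ${\rm Int}(h)\circ\theta$ normalizes $T$. This automorphism fixes $v$, hence $\lambda$, so it commutes with $D_0$. Therefore $\theta D_0\theta^{-1}\equiv D_0$ modulo $\pi^k$. The average $D$ of the $\theta D_0\theta^{-1}$ is a derivation of $\fm$ commuting with $\Theta$. By Lemma 4.3, $D\equiv D_0$ modulo $\pi^\ell$.

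\smallskip
{\it An invariant grading.} If $\gamma$ is algebraic over $K$ and $\omega(\gamma-i)<\ell$ for all integers $i$ with $|i|\leqslant n$, then $(D_0-\gamma)^{-1}(D-D_0)$ has entries of positive valuation, so $D-\gamma$ is invertible. Thus each eigenvalue $\gamma$ of $D$ satisfies $\omega(\gamma-i)\geqslant\ell$ for some such $i$. Nonzero integers of absolute value at most $3n$ have valuation less than $\ell$. So $i$ is unique, and if $\gamma$, $\gamma'$ and $\gamma+\gamma'$ are all eigenvalues, the integer attached to the third is the sum of those attached to the first two. Let $\fm'(i)$ be the sum of the generalized eigenspaces attached to $i$. These subspaces are Galois-stable, hence defined over $K$, and they form a $\Theta$-stable grading of the Lie algebra $\fm$.

Put $\Lambda_i=\Lambda\cap\fm'(i)$. By the Cayley-Hamilton theorem, $(D-i)^n\Lambda_i\subset\pi^\ell\Lambda$, and hence $(D_0-i)^n\Lambda_i\subset\pi^\ell\Lambda$. For $j\ne i$ with $|j|\leqslant n$ we have $n\,\omega(j-i)<\ell$. So the $\fm(j)$-component of any element of $\Lambda_i$ lies in $\pi\Lambda$. In other words, the image of $\Lambda_i$ in $\Lambda/\pi\Lambda$ lies in that of $\Lambda\cap\fm(i)$. This image has dimension $\dim\fm'(i)$, and these dimensions add up to $\dim\fm$. It follows that $\dim\fm'(i)=\dim\fm(i)$ for all $i$, and by Nakayama's lemma that $\Lambda=\bigoplus\Lambda_i$.

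\smallskip
{\it The torus.} As $\fm(1)\neq0$, the new grading defines a nontrivial $\Theta$-invariant cocharacter of ${\rm Aut}(\fm)^\circ$, which is the adjoint group of $M$. A positive multiple of it lifts uniquely to $M$. The image $S'$ of the lift is a nontrivial split torus of $M\cap G$, and the maximal bounded subgroup of $S'(K)$ stabilizes $\Lambda=\bigoplus\Lambda_i$.

The stabilizer of $\Lambda$ in $M(K)$ is bounded, since ${\rm Ad}$ is a finite morphism [P2, Lemma 1.3]. So it fixes a point $z'$, and $z'\in\cB(Z_M(S')/K)$ by 4.1(b). This stabilizer also contains $\sM^\circ_z(\cO)$, so by (G2), $z'$ lies in the closure of the facet of $z$. By 4.1(c), $d(z,z')$ is bounded in terms of $n$. Hence $d(x,z')\ll\ve$.\epf

\smallskip
Fix a maximal $K$-split torus $S$ of $G$, and let $M$ be the derived group of $Z_H(S)$. Write $\cB(Z_H(S)/K)=\cE\times\cB(M/K)$, where $\cE$ is an affine space under $V(C')$ and $C'$ is the maximal split central torus of $Z_H(S)$. The groups $\Theta$ and $N(K)=N_G(S)(K)$ act on both factors. So
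\[
\cB(Z_H(S)/K)^\Theta=\cA\times Y,\qquad\cA=\cE^\Theta,\quad Y=\cB(M/K)^\Theta,
\]
and $\cA$ is an affine space under $V(C')^\Theta=V(S)$.

\hd{Proposition 4.5.} {\it The diameter of $Y$ is $\ll\ve$. Every $x\in\cB(H/K)^\Theta$ is at distance $\ll\ve$ from $g(\cA\times Y)$ for some $g\in G(K)$.}

\pf If $Y$ contained two points at distance at least $c_1\ve$, Proposition 4.4 would give a split torus $SS'$ of $G$ larger than $S$. This proves the first assertion.

For the second, we construct split tori $S_i\subset G$ and points $x_i\in\cB(Z_H(S_i)/K)^\Theta$, starting from $S_0=1$ and $x_0=x$. Let $\widetilde S$ be a maximal split torus of $G$ containing $S_i$. If $\widetilde S$ is central in $Z_H(S_i)$, we stop. In that case $Z_H(S_i)=Z_H(\widetilde S)$, so $x_i$ lies in a $G(K)$-translate of $\cA\times Y$.

Otherwise, $\widetilde S(K)$ has unbounded orbits in the building of the derived group of $Z_H(S_i)$, and it preserves the set of $\Theta$-fixed points there. So Proposition 4.4 applies to the component of $x_i$ in that building. It gives a larger split torus $S_{i+1}=S_iS'$ of $G$ such that $x_i$ is within $c_2\ve$ of $\cB(Z_H(S_{i+1})/K)$. This set is closed, convex and $\Theta$-stable, so its point $x_{i+1}$ nearest to $x_i$ is fixed by $\Theta$. The construction stops after at most $n$ steps.\epf

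\hd{Theorem 4.6.} {\it Let $H$ be a connected reductive $K$-group, $\Theta$ a finite group of $K$-automorphisms of $H$ whose order is nonzero in $K$, and $G=(H^\Theta)^\circ$. Put $\ve=0$ if $p\nmid\#\Theta$, and $\ve=\omega(p)/(p-1)$ otherwise. There are a constant $c$, depending only on $\dim H$, and a $G(K)$-equivariant map $\iota:\cB(G/K)\to\cB(H/K)^\Theta$ such that, for the metrics of {\rm4.2}:

{\rm(i)} $d(x,x')\leqslant d(\iota(x),\iota(x'))\leqslant d(x,x')+c\ve$ for all $x,x'\in\cB(G/K)$;

{\rm(ii)} every point of $\cB(H/K)^\Theta$ is within $c\ve$ of a point in the image of $\iota$.}

\pf If $\ve=0$, this follows from Theorem 3.6 and (P). So let $\ve>0$.

The group $N(K)$ acts affinely on $\cA$, with the Weyl group action as linear part. An element $z\in Z_G(S)(K)$ acts by the vector $v\in V(S)$ with $\chi(v)=-\omega(\chi(z))$ for all $K$-characters $\chi$ of $Z_H(S)$. These characters span $\bQ\otimes\X^*(S)$, so the same formula holds for all $K$-characters of $Z_G(S)$. By [T, 1.2], we may therefore identify $\cA$, equivariantly for $N(K)$, with the apartment of $S$ in $\cB(G/K)$.

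For $x\in\cA$, let $\bar x$ be its image in $A=\cA/V(C)$, where $C$ is the maximal split central torus of $G$. Put $P_x=\sG^\circ_{\bar x}(\cO)$ and
\[
Y_x=\{y\in Y\mid P_x\text{ fixes }(x,y)\}.
\]
This set is closed, convex and bounded. We claim that it is nonempty.

Suppose first that $\bar x$ is a vertex. By 4.1(b), $P_x$ fixes a point of $\cB(H/K)^\Theta$. As $P_x\supset\sS(\cO)$, this point has the form $(x',y)\in\cA\times Y$. The reflections in the walls through $\bar x$ fix $x'$ by 4.1(a), so $x'\in x+V(C)$. The group $C(K)$ commutes with $P_x$, acts trivially on $Y$, and acts on $x+V(C)$ by a cocompact group of translations. By convexity, $P_x$ fixes $(x,y)$. For general $x$, consider the set of $x'\in\cA$ such that $P_x$ fixes a point of $\{x'\}\times Y$. It is convex. It contains every $x'$ lying over a vertex of the facet of $\bar x$, because $P_x\subset P_{x'}$. So it contains $x$, and the claim is proved.

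Let $y_x\in Y_x$ be the circumcenter of $Y_x$ [BrT1, \S3.2], and put $\iota(x)=(x,y_x)$. This map on $\cA$ is $N(K)$-equivariant, and $P_x$ fixes $\iota(x)$. Suppose that $gx=x'$, with $g\in G(K)$ and $x,x'\in\cA$. By 4.1(a), $hg\in N(K)$ for some $h\in P_{x'}$. Then
\[
g\,\iota(x)=h^{-1}\iota(hgx)=h^{-1}\iota(x')=\iota(x').
\]
So $\iota$ extends to a $G(K)$-equivariant map on $\cB(G/K)=G(K)\cA$.

To prove (i) we may assume that $x,x'\in\cA$. Then $d(\iota(x),\iota(x'))^2=d(x,x')^2+d(y_x,y_{x'})^2$, and the first assertion of Proposition 4.5 applies. Every point of $g(\cA\times Y)$ is within the diameter of $Y$ of $\iota(g\cA)$, so Proposition 4.5 also gives (ii).\epf

\hd{Remark 4.7.} Take $H={\rm PGL}_2$, and let $A$ be the apartment of the diagonal torus.

(i) The bound in Theorem 4.6(ii) is sharp up to the value of $c$. Let $p>0$, let $K$ be of characteristic zero and contain a root of unity $\zeta$ of order $p$, and let $\Theta$ be generated by $\theta={\rm Int}({\rm diag}(\zeta,1))$. Then $G$ is the diagonal torus, and by 4.1(b) any equivariant map $\iota$ has its image in $A$. Let $x\in A$, and let $u\ne1$ be upper triangular and unipotent. The point $ux$ is fixed by $\theta$ if and only if $u^{-1}\theta(u)$ fixes $x$, that is, if and only if $\psi_u(x)\geqslant-\omega(\zeta-1)=-\ve$. When equality holds, $ux$ is at distance $\sqrt2\,\ve$ from $A$.

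(ii) The hypothesis that $\#\Theta$ is nonzero in $K$ cannot be omitted, even if $G$ is assumed to be reductive. Let $K$ have characteristic $p>0$, let $q\geqslant4$ be a power of $p$, and let $\Theta$ be the upper triangular subgroup of ${\rm PGL}_2(\mathbb F_q)$, acting by conjugation. Then $G$ is trivial, whereas $\Theta$ fixes a half-line of $A$.

\bigskip
\centerline{\bf References}

\rf{An} S.\,Anantharaman, {\it Sch\'emas en groupes, espaces homog\`enes et espaces alg\'ebriques sur une base de dimension 1}. M\'em.\,Soc.\,Math.\,France {\bf33}(1973).

\rf{BLR} S.\,Bosch, W.\,L\"utkebohmert and M.\,Raynaud, {\it N\'eron models}. Springer (1990).

\rf{Br} E.\,Breuillard, {\it On the joint spectral radius}. In: Analysis at Large, Springer (2022).

\rf{BrT1} F.\,Bruhat and J.\,Tits, {\it Groupes r\'eductifs sur un corps local, I}. Publ.\,Math.\,IHES {\bf41}(1972).

\rf{BrT2} F.\,Bruhat and J.\,Tits, {\it Groupes r\'eductifs sur un corps local, II}. Publ.\,Math.\,IHES {\bf60}(1984).

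\rf{BrT3} F.\,Bruhat and J.\,Tits, {\it Sch\'emas en groupes et immeubles des groupes classiques sur un corps local, I, II}. Bull.\,Soc.\,Math.\,France {\bf112}(1984) and {\bf115}(1987).

\rf{CGP} B.\,Conrad, O.\,Gabber and G.\,Prasad, {\it Pseudo-reductive groups}, 2nd ed. Cambridge U.\,Press (2015).

\rf{CR} C.\,Curtis and I.\,Reiner, {\it Representation theory of finite groups and associative algebras}. Interscience (1962).

\rf{SGA3} M.\,Demazure and A.\,Grothendieck, {\it Sch\'emas en groupes, II}. Lecture Notes in Math.\,{\bf152}, Springer (1970).

\rf{La} E.\,Landvogt, {\it Some functorial properties of the Bruhat-Tits building}. J.\,reine angew.\,Math.\,{\bf518}(2000).

\rf{Lo} J.\,Louren\c co, {\it Th\'eorie de Bruhat-Tits pour les groupes quasi-r\'eductifs}. arXiv:2001.05362.

\rf{MSV} B.\,M\"uhlherr, K.\,Struyve and H.\,Van Maldeghem, {\it Descent of affine buildings, I. Large minimal angles}. Trans.\,Amer.\,Math.\,Soc.\,{\bf366}(2014); arXiv:1201.4245.

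\rf{P1} G.\,Prasad, {\it Elementary proof of a theorem of Bruhat-Tits-Rousseau and of a theorem of Tits}. Bull.\,Soc.\,Math.\,France {\bf110}(1982).

\rf{P2} G.\,Prasad, {\it A new approach to unramified descent in Bruhat-Tits theory}. Amer.\,J.\,Math.\,{\bf142}(2020). We use the numbering of arXiv:1611.07430, whose 1.8 and 1.9 are cited in [P3] as 1.9 and 1.10.

\rf{P3} G.\,Prasad, {\it Finite group actions on reductive groups and buildings and tamely-ramified descent in Bruhat-Tits theory}. Amer.\,J.\,Math.\,{\bf142}(2020); arXiv:1705.02906.

\rf{PY1} G.\,Prasad and J.-K.\,Yu, {\it On finite group actions on reductive groups and buildings}. Invent.\,Math.\,{\bf147}(2002).

\rf{PY2} G.\,Prasad and J.-K.\,Yu, {\it On quasi-reductive group schemes}. J.\,Alg.\,Geom.\,{\bf15}(2006).

\rf{Rou} G.\,Rousseau, {\it Immeubles des groupes r\'eductifs sur les corps locaux}. Thesis, Orsay (1977).

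\rf{Ro} L.\,Rowen, {\it Polynomial identities in ring theory}. Academic Press (1980).

\rf{St} K.\,Struyve, {\it Descent of affine buildings, II. Minimal angle $\pi/3$ and exceptional quadrangles}. Trans.\,Amer.\,Math.\,Soc.\,{\bf366}(2014); arXiv:1201.4248.

\rf{T} J.\,Tits, {\it Reductive groups over local fields}. Proc.\,Symp.\,Pure Math.\,{\bf33}, Part I (1979).

\rf{Y} J.-K.\,Yu, {\it Smooth models associated to concave functions in Bruhat-Tits theory}. In: Autour des sch\'emas en groupes, III, Panoramas et Synth\`eses {\bf47}(2015).

\end{document}
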